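\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Hy{\mathbb H}
\def\CC{\mathcal C}
\def\LL{\mathcal L}
\def\OO{\mathcal O}
\def\VV{\mathcal V}
\def\EE{\mathcal E}
\def\FF{\mathcal F}
\def\TT{\mathcal T}
\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}
\def\uu{\underline u}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}[1]{\noindent{\bf #1}}
\def\qed{\hfill$\square$\medskip}

\title{The Kneser--Poulsen conjecture and an obstacle problem\\ in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\geq 2$, we show that contracting the centers of finitely many balls of arbitrary radii, in $\R^d$ or in $S^d$, cannot increase the volume of their union or decrease the volume of their intersection. This proves the Kneser--Poulsen conjecture. The first configuration determines a fully nonlinear elliptic operator, built from the Legendre polynomial of degree $d$. The second determines a family of obstacles for this operator, indexed by hyperbolic $(d+1)$-space. The value of the obstacle problem is subharmonic up to a small error, and the volume inequalities follow from the maximum principle.
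\end{abstract}

\section{Introduction}

Given points $p_1,\dots,p_N$ and $q_1,\dots,q_N$ in $\R^d$ or in the unit sphere $S^d$, one says that $(q_i)$ is a \emph{contraction} of $(p_i)$ if ${\rm dist}(q_i,q_j)\leq{\rm dist}(p_i,p_j)$ for all $i,j$. Poulsen \cite{P} in 1954 and Kneser \cite{K} in 1955 asked whether the volume of a union of congruent Euclidean balls can only decrease when the centers are contracted. The conjecture is now usually stated for arbitrary radii and for intersections as well, in the form
\begin{equation}\label{KP}
\vol\bigcup_{i=1}^N B(q_i,r_i)\leq\vol\bigcup_{i=1}^N B(p_i,r_i),\qquad
\vol\bigcap_{i=1}^N B(q_i,r_i)\geq\vol\bigcap_{i=1}^N B(p_i,r_i).
\end{equation}
We shall prove the following.

\begin{theorem}\label{euclid}
Let $d\geq2$. The inequalities (\ref{KP}) hold in $\R^d$ for every $N$, every contraction and all radii $r_i>0$.
\end{theorem}

The main cases known so far are the following.\medskip

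\noindent{\bf 1. Continuous contractions.} Csik\'os \cite{Cs} treated configurations joined by a motion along which all distances are monotone.\medskip

\noindent{\bf 2. The plane.} Bezdek and Connelly \cite{BC} proved (\ref{KP}) whenever such a motion exists in $\R^{d+2}$. One always exists in $\R^{2d}$, so this settles $d=2$.\medskip

\noindent{\bf 3. Few balls.} Gromov \cite{Gr} proved the intersection inequality for $N\leq d+1$, and both inequalities were obtained for $N\leq d+3$ in \cite{BC}. Very recently, Wu and Peng \cite{WP} reached $N\leq d+4$, and Arman, Bondarenko, Prymak and Radchenko \cite{ABPR} reached $N\leq d+5$.\medskip

\noindent{\bf 4. Special configurations.} There are results for balls with few mutual intersections \cite{Go}, for uniform and coordinatewise contractions \cite{BN,ABPR}, and for hemispheres in $S^d$ \cite{BC2}. Entropic analogues are due to Aishwarya and Li \cite{AL}.\medskip

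The conjecture has remained open in every dimension $d\geq3$. We shall deduce it, in section 5, from its spherical counterpart. Let $\sigma$ be the uniform probability measure on $S^d$.

\begin{theorem}\label{sphere}
Let $d\geq2$, and let $p_i,q_i\in S^d$ satisfy $p_i\cdot p_j\leq q_i\cdot q_j$ for all $i,j$. Then, for all $t_1,\dots,t_N\in(-1,1)$,
\begin{equation}\label{slepian}
\sigma\{\theta;\ \theta\cdot p_i<t_i\ \hbox{for all } i\}\leq\sigma\{\theta;\ \theta\cdot q_i<t_i\ \hbox{for all } i\}.
\end{equation}
Consequently, (\ref{KP}) holds in $S^d$ for all radii $r_i\in(0,\pi)$.
\end{theorem}

Note that (\ref{slepian}) is Slepian's inequality \cite{Sl} with the Gaussian measure replaced by $\sigma$.

The proof uses no motion between the two configurations. Regard $S^d$ as the boundary of hyperbolic space $\Hy^{d+1}$. The right-hand side of (\ref{slepian}) is then the value at the origin of a harmonic function. We encode the first configuration by a convex body in $\Hy^{d+1}$, and define in section 2 a functional $V$ on functions on its polar dual. The second configuration gives an obstacle $\Psi_o$ for each $o\in\Hy^{d+1}$. Let $\VV(o)$ be the supremum of $V$ over a convex class of functions below $\Psi_o$. We show in section 4 that the contraction hypothesis makes $\VV$ almost subharmonic, and that $\VV$ is at least the left-hand side of (\ref{slepian}) at the origin, up to a small error. The function $\VV$ is only defined on an open subset of $\Hy^{d+1}$, and section 3 shows that its boundary values there are nonpositive. The required existence theorem is proved in the Appendix.

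Several ingredients have earlier sources. The polar dual is the one used by Hodgson and Rivin \cite{HR}. The functional $V$ is a transgression in the sense of Chern \cite{Ch}, and is related to Weyl's tube formula \cite{W}. It comes from a variant of the Thom form of Mathai and Quillen \cite{MQ}. The operator is a real relative of the general inverse $\sigma_k$ operators \cite{Li}, and its second order estimate follows the subsolution method of \cite{Gu,Sz}. Obstacles are handled by penalization, much as in \cite{Be}. The result of section 3 is analogous to the theorem of Demailly and P\u aun \cite{DP} that a nef class of positive volume is big.

\section{A volume functional on the polar of a convex body}

Throughout, $d\geq2$ and $n=d+1$. Define
\[
\gamma_0=1,\qquad \gamma_j=\frac{2j-1}{2d+1-2j}\,\gamma_{j-1}\quad(1\leq j\leq n/2).
\]
For $m\in\{d,n\}$ and symmetric $m\times m$ matrices $H$ and $A\geq0$, write $\det(H+sA)=\sum_ks^kD_k(H,A)$, and set
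\begin{gather*}
P_A(H,\beta)=\sum_{2j\leq m}(-1)^j\gamma_j\beta^{2j}D_{2j}(H,A),\\
\CC_A=\{(H,\beta);\ H>0\ \hbox{ and }\ P_A(H,s\beta)>0\ \hbox{for } 0\leq s\leq1\}.
\end{gather*}
The polynomial $R_d(x)=\sum_j(-1)^j\gamma_j\binom d{2j}x^{d-2j}$ is the monic Legendre polynomial. Its analogue $R_n(x)=\sum_j(-1)^j\gamma_j\binom n{2j}x^{n-2j}$ satisfies $R_n'=nR_d$ and $(x^2-1)R_n''=n(n-1)R_n$, so that $R_n=(x^2-1)R_d'/d$. Both have only real roots. Those of $R_d$ lie in $(-1,1)$, and the largest root of $R_n$ is $1$.

\begin{lemma}\label{cone}
\begin{enumerate}
\item If $A>0$, then $\CC_A$ is an open convex cone. It is stable under adding a nonnegative matrix to $H$ and under decreasing $|\beta|$. On it, $G=P_A^{1/m}$ is concave and nonincreasing in $|\beta|$, and $\partial G/\partial H$ is positive definite.
\item If $A>0$ and $m=d$, then $(A,1)\in\CC_A$. If $m=n$, then $P_A(A,1)=0$.
\item If $A\geq0$, then $\CC_A$ is the increasing union of the cones $\CC_{A+\eps I}$ as $\eps\downarrow0$. It is therefore an open convex cone with the same stability properties. It contains $(H,1)$ whenever $H>A$.
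\end{enumerate}
\end{lemma}
\pf{Proof.} For $A>0$ we may assume $A=I$. Then $P_I(H,1)$ is a symmetric multi-affine polynomial in the eigenvalues of $H$, and $P_I(xI,1)=R_m(x)$. By the Grace--Walsh--Szeg\H o theorem \cite{RS}, such a polynomial has no zero with all its arguments in the upper half-plane if its diagonal restriction has none. Hence $s\mapsto P_I(H+sI,\beta)$ has only real roots, for every real $\beta$.

By G\aa rding's theorem \cite{Ga}, the set where all these roots are negative is a convex cone, it is the component of $(I,0)$ in $\{P_I\neq0\}$, and $P_I^{1/m}$ is concave on it. This cone is symmetric in $\beta$, and its section by $\beta=0$ is $\{H>0\}$. It therefore equals $\CC_I$. A concave even function of $\beta$ is nonincreasing in $|\beta|$. Concavity and homogeneity give $dG(E,0)\geq(\det E)^{1/m}$ for all $E>0$, so $\partial G/\partial H>0$. This proves 1), and 2) follows from the location of the roots of $R_m$. For the same reason, $(H,1)\in\CC_A$ when $H>A>0$.

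For $A>0$, membership in $\CC_A$ depends only on $\beta$ and on the eigenvalues of $H$ relative to $A$, and it persists when these eigenvalues increase. So the cones in 3) increase, and their union contains $\CC_A$ by continuity. Conversely, if $(H,\beta)\in\CC_{A+\eps_0I}$, then this cone contains $(H,\beta/r)$ for some $r<1$. Concavity gives $P_{A+\eps I}(H,s\beta)\geq(1-r)^m\det H$ for $\eps\leq\eps_0$ and $0\leq s\leq1$, and we let $\eps\to0$. \qed

Let $\ip\cdot\cdot$ be the Lorentz product on $\R^n\times\R$, negative on the last factor. Let $\Hy=\Hy^n$ be the upper sheet of $\{\ip oo=-1\}$, and $o_0=(0,1)$. The open unit ball of $\R^n$ is identified with $\Hy$ by $v\mapsto(v,1)/\sqrt{1-|v|^2}$.

Fix a compact convex body $K$ in this ball, with smooth boundary of positive curvature, and let $t$ be its support function. For $p\in S^d$, set
\[
z(p)=\frac{(p,t(p))}{\sqrt{1-t(p)^2}},\qquad \nu(p)=\frac{(Dt(p),1)}{\sqrt{1-|Dt(p)|^2}}.
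\]
Thus $\nu(p)\in\partial K$, and $z(p)$ is the outer unit normal there. The polar dual of $K$ is $X=z(S^d)$, which we identify with $S^d$. Since $\ip z\nu=\ip{dz}\nu=0$, the tensor $g=\ip{dz}{dz}$ is a Riemannian metric on $X$. The tensor $A=\ip{d\nu}{dz}$ is positive definite, and $\nabla^2z=-g\,z+A\,\nu$. Matrices will always be written in $g$-orthonormal frames. All these objects are Lorentz covariant.

For $h\in C^\infty(X)$, define
\[
Y_h=hz+\nabla h,\qquad \beta=\sqrt{1+|Y_h|^2},\qquad H=\nabla^2h+hg,\qquad M(h)=c_d\,\beta^{-(2d+1)}P_A(H,\beta).
\]
The constant $c_d=\Gamma(d+\frac12)/(\pi^{n/2}\Gamma(\frac d2))$ makes $c_d(1+|Y|^2)^{-(2d+1)/2}dY$ a probability measure on $\R^n$. Let $\Phi$ be the distribution function of the first coordinate under this measure. Since $R_d(1)=2^d(d!)^2/(2d)!$, the duplication formula gives
\begin{equation}\label{const}
c_dR_d(1)=d/|S^d|.
\end{equation}

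Say that $h$ is \emph{admissible} if $(H,\beta)\in\CC_A$ at every point. Since $\beta$ is convex in $h$, the admissible functions form a convex set, which is open in the $C^2$ topology. For $o\in\Hy$, the function $h_o=-\ip zo$ satisfies
\begin{equation}\label{ho}
\beta(h_o)=-\ip\nu o,\qquad H(h_o)=\beta(h_o)A.
\end{equation}
It is therefore admissible, and so is $h+sh_o$ whenever $h$ is admissible and $s\geq0$. We write $h_0$ for $h_{o_0}$.

\begin{proposition}\label{V}
There is a functional $V$ on $C^\infty(X)$ with the following properties.
\begin{enumerate}
\item Its derivative is $dV(h)\xi=\int_XM(h)\xi$. In particular, $V$ is nondecreasing on admissible functions.
\item $V(h_o)=0$ for all $o\in\Hy$.
\item $V(h)\leq\Phi(\min h)$ for all admissible $h$.
\item If $h\leq C_0$ is admissible, then $|h|$, $|\nabla h|$ and $\int_X\det(H+g)$ are bounded in terms of $K$ and $C_0$.
\end{enumerate}
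\end{proposition}

The proof relies on a closed form on the tangent bundle $T\Hy=\{(\nu,Y);\ \ip\nu Y=0\}$. Consider the $\nu^\perp$-valued $1$-forms $\alpha=d\nu$ and $\vartheta=dY-\ip Y{d\nu}\nu$. In an oriented orthonormal frame of $\nu^\perp$, expand
\[
(\vartheta^1+s\alpha^1)\wedge\dots\wedge(\vartheta^n+s\alpha^n)=\sum_ks^k\Theta_k,
\]
and set, with $\beta=\sqrt{1+|Y|^2}$,
\[
\Omega=c_d\sum_{2j\leq n}(-1)^j\gamma_j\beta^{2j-2d-1}\Theta_{2j}.
\]

\begin{lemma}\label{closed}
The form $\Omega$ is closed.
\end{lemma}
\pf{Proof.} The covariant exterior derivatives of $\alpha$ and $\vartheta$ are $0$ and $\ip Y\alpha\wedge\alpha$. Hence $d\Theta_k=(k+1)\ip Y\alpha\wedge\Theta_{k+1}$, where $\Theta_{-1}=\Theta_{n+1}=0$. The product of $\ip Y{\vartheta+s\alpha}$ with $\sum_ks^k\Theta_k$ vanishes, which means that
\[
\ip Y\vartheta\wedge\Theta_k=-\ip Y\alpha\wedge\Theta_{k-1}\qquad(0\leq k\leq n+1).
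\]
Since $d\beta=\ip Y\vartheta/\beta$, we get
\[
d\Omega=c_d\ip Y\alpha\wedge\sum_j(-1)^j\gamma_j\Big[(2d+1-2j)\beta^{2j-2d-3}\Theta_{2j-1}+(2j+1)\beta^{2j-2d-1}\Theta_{2j+1}\Big].
\]
The sum telescopes by the definition of $\gamma_j$. The remaining term vanishes because $\ip Y\alpha\wedge\Theta_n=0$. \qed

As $T\Hy$ is contractible, $\Omega=d\omega$ for some form $\omega$. We orient $X$ by the outer normal $z$ in $\nu^\perp$ and define
\[
V(h)=\int_X(\nu,Y_h)^*\omega.
\]

We shall also compute $V$ by filling in $X$. After a Lorentz transformation, assume that $0$ is interior to $K$, so that $t>0$ on $\R^n\setminus\{0\}$. For $\rho>0$, let $\varphi=\zeta(t)$, where $\zeta$ is smooth and convex, equal to a positive constant near $0$, and $\zeta(s)=s$ for $s\geq\rho$. The graph $X_\rho$ of $\varphi$ is a spacelike hypersurface, which we identify with $\R^n$. Its metric $g$ is equivalent to the Euclidean one, uniformly in $\rho$. Its future unit normal $\nu$ has differential $A=D^2\varphi/\sqrt{1-|D\varphi|^2}\geq0$.

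For a function $u$ on $X_\rho$, set $H=\nabla^2u$ and $\beta=\sqrt{1+|\nabla u|^2}$, and define $M(u)$ and admissibility as before, now with $m=n$. Then $(\nu,\nabla u)^*\Omega=M(u)\,d\!\vol$. The functions $u=-\ip\cdot o$, among which is $\varphi$ itself, again satisfy $H=\beta A$.

On $\{t\geq\rho\}$, the hypersurface $X_\rho$ is the cone $\{rz\}$ over $X$. We extend functions on $X$ to this cone by $h(rz)=rh(z)$. The extension has gradient $Y_h$. Its Hessian and the tensor $A$ vanish in the radial direction, and their tangential blocks are those of $X$ divided by $r$. Suppose that $\mathcal D\subset X_\rho$ is bounded by a smooth radial graph in $\{t\geq\rho\}$, and that $\nabla u=\nabla h$ on $\partial\mathcal D$. Then Stokes' theorem gives
\begin{equation}\label{stokes}
V(h)=\int_{\mathcal D}M(u).
\end{equation}

\pf{Proof of Proposition \ref{V}.} 1) Along a path $h_s$, we have $\vartheta=H$ and $\alpha=A$ in the directions of $X$, and neither has a component along $z$. In the $s$-direction, $\alpha=0$ and $\vartheta=\dot h_sz+\nabla\dot h_s$. So $\Omega$ pulls back to $M(h_s)\dot h_s\,ds\wedge d\!\vol$, and Stokes' theorem applies. Monotonicity follows because the admissible functions form a convex set on which $M>0$.

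2) Use (\ref{stokes}) with $u=-\ip\cdot o$, for which $M(u)=0$ by Lemma \ref{cone}.

3) Assume again that $0$ is interior to $K$, so that $h_0>0$. Apply (\ref{stokes}) to $u=s\varphi$ with $s\geq1$. The map $\nu$ has Jacobian $\det A$ and covers $K$ with degree one. Writing $r={\rm dist}(\nu,o_0)$ and $\beta^2=1+s^2\sinh^2r$, we obtain
\[
V(sh_0)=c_d\int_K\beta^{-d}R_n\Big(\frac{s\cosh r}\beta\Big)\,d\!\vol_\Hy.
\]
Change to the variable $Y\in\R^n$ with the same direction as $\nu$ and with $|Y|=s\sinh r$. Since $0\leq R_n(x)\leq x^n$ for $x\geq1$, dominated convergence gives $V(sh_0)\to1$ as $s\to\infty$. By 1), $V(h+sh_0)-V(sh_0)=O(s^{-n})$ for any fixed $h$.

Now let $h$ be admissible, $x_1\in X$, and $k=h_{\nu(x_1)}$. Then $k\geq0$, and at $x_1$ we have $k=0$, $\nabla k=0$ and $\nabla^2k=A$. For $r>0$,
\[
1-V(h)\geq1-V(h+rk)=\int_0^\infty\!\!\int_XM(h+rk+sh_0)\,h_0\,ds.
\]
The integrand is positive. Write $x=\exp_{x_1}(y/r)$ and let $r\to\infty$. The value of $h+rk+sh_0$ tends to $h(x_1)+sh_0(x_1)$, its gradient tends to a constant plus $Ay$, and $r^{-d}P_A\to\det A$. By Fatou's lemma,
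\[
1-V(h)\geq c_d\int_{\{Y_1>h(x_1)\}}(1+|Y|^2)^{-(2d+1)/2}dY=1-\Phi(h(x_1)).
\]

4) Since $H>0$, we have $\max h\geq0$ and $\nabla^2h\geq-C_0g$. This bounds $|h|$ and $|\nabla h|$. In a coordinate ball, $H+g$ is then dominated by the Hessian of the Lipschitz convex function $h+C|x|^2$. The integral of its determinant is the volume of its gradient image, which is bounded. \qed

\section{Admissible functions of positive volume can be lowered}

\begin{proposition}\label{lower}
Given $\delta>0$ and $C_0$, there is $\eta>0$ with the following property. For every admissible $h\leq C_0$ with $V(h)\geq\delta$, there is an admissible $h'\leq h-\eta$.
\end{proposition}

We assume that $0$ is interior to $K$ and work on $X_\rho$, for a small $\rho$ to be chosen. In this section, $C$ depends only on $K$ and $C_0$. The proof will use two lemmas.

\begin{lemma}\label{fill}
There are $\eps_1\in(0,\rho)$ and a smooth function $u$ on $\{t\leq1\}$, admissible with respect to $A+\eps_1g$, such that, with $u_0=u(0)$:
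\begin{enumerate}
\item on $\{t\leq\frac12\}$, we have $|\nabla u|\leq C$ and $P_{A+\eps_1g}(H,\beta)\leq C\rho$;
\item $u\leq h+\rho$ on $\{t=1\}$;
\item $u-u_0\geq h-\max(u_0,C\rho)$ on $\{\rho\leq t\leq1\}$.
\end{enumerate}
\end{lemma}
\pf{Proof.} For any function $u$ on $X_\rho$,
\begin{equation}\label{flat}
\nabla^2u=D^2u+\frac{Du\cdot D\varphi}{1-|D\varphi|^2}\,D^2\varphi.
\end{equation}
In particular $\nabla^2|p|^2\geq2g$, because $p\cdot D\varphi\geq0$. For small $s>0$, the function $v=h+s|p|^2$ is therefore admissible on $\{\rho\leq t\leq3\}$. Indeed, its Hessian dominates the block diagonal matrix $\nabla^2h+2sg$, whose tangential block lies in the $d$-dimensional cone for the slightly perturbed $\beta$. The function $\uu=2\varphi+s|p|^2$ is admissible on $\{t\leq3\}$, since $\nabla^2\uu>2\beta(\varphi)A$ and $\beta(\uu)\leq2\beta(\varphi)$. Choose $s$ so that also $v<h+\rho$ on $\{t=1\}$. Then choose $\eps_1<\rho$ so that both functions remain admissible for $A+\eps_1g$.

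Embed $\{t\leq3\}$ in a closed manifold $\Sigma$. Extend $g$ and $A+\eps_1g$ as positive definite tensors, extend $\uu$ to $\Sigma$, and extend $v$ to $\Sigma\setminus\{t<\rho\}$. Take a tensor $\chi\geq0$ that vanishes on $\{t\leq2\}$ and is so large outside $\{t<3\}$ that both extensions are admissible for $H=\nabla^2+\chi$. For the rest of this proof, $M$ is the operator associated with these data.

Choose $C$ with $\uu-C<h$ on $\{t=1\}$, and let $C_1=1+\max_{t=1}h$. Take a smooth $\Psi$ on $\Sigma$, strictly above $\uu-C$ and $v$, with $\Psi\leq h+\rho$ on $\{t=1\}$ and $\Psi\geq C_1+1$ on $\{t\leq\frac12\}$. For small $\eps\in(0,\rho)$, Theorem \ref{pde} of the Appendix gives an admissible $u$ with
\[
\uu-C<u<\Psi,\qquad M(u)=\eps(\Psi-u)^{-2}.
\]
Property 2) holds. On $\{t\leq1\}$, the function $u$ is geodesically convex, so $-C\leq u\leq C_1$ there. This gives 1).

We may take $\eps$ so small that $M(v)>\eps(\Psi-v)^{-2}$. At a positive maximum of $v-u$ outside $\{t\leq\rho\}$, we would have $M(u)\geq M(v)>\eps(\Psi-u)^{-2}$, which is impossible. On $\{t=\rho\}$, we have $v-u\leq C\rho-u_0$. Hence $v-u\leq(C\rho-u_0)_+$ on $\{\rho\leq t\leq1\}$, and 3) follows. \qed

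\begin{lemma}\label{slice}
Let $0<\tau<1$, and let $\rho/\tau$ be small in terms of $K$ and $C_0$. Set $\tilde u=u-u_0+\tau\varphi^2+\tau/8$. Then
\[
h^\tau(p)=\min_{\rho\leq s\leq1/2}\frac{\tilde u(sp)}s\qquad(t(p)=1),
\]
extended homogeneously, is an admissible function on $X$. It satisfies $V(h^\tau)\leq C\tau$, and $h^\tau\leq h-u_0+\tau$ on $\{t=1\}$.
\end{lemma}
\pf{Proof.} By Lemma \ref{cone}, $u$ is admissible for $A$. So is $\tilde u$, because $\nabla^2\varphi^2\geq2\varphi\beta(\varphi)A$ and $|\nabla\varphi^2|\leq2\varphi\beta(\varphi)$. On $\{t\leq\frac12\}$, the gradients of $\tilde u$ and $u$ differ by $O(\tau)$, and $0\leq\nabla^2(\tilde u-u)\leq C\tau(A+g)$. Mixed discriminants of nonnegative matrices are monotone, so
\[
0<M(\tilde u)\leq C\rho+C(\tau+\eps_1)\det(\nabla^2u+A+g).
\]
By (\ref{flat}), $\nabla^2u+A+g\leq D^2(u+C\varphi+|p|^2)$, and the function on the right has bounded gradient. Therefore
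\begin{equation}\label{mass}
\int_{\{t\leq1/2\}}M(\tilde u)\leq C\tau.
\end{equation}

The rays of the cone are geodesics, so $y(s)=\tilde u(sp)$ has $y''>0$ for $s\geq\rho$. Thus $sy'-y$ is increasing. It is at most $C\rho-\tau/8<0$ at $s=\rho$, and at least $\tau/4-\tau/8-C\rho>0$ at $s=\frac12$. The minimum defining $h^\tau$ is therefore unique, interior and nondegenerate. Hence $h^\tau$ is smooth, and it touches $\tilde u$ from below along a smooth radial graph.

On this graph the gradients agree, and $\nabla^2\tilde u-\nabla^2h^\tau$ is nonnegative of rank one. It follows that the Schur complement of the radial entry of $\nabla^2\tilde u$ is the tangential block of $\nabla^2h^\tau$. Since $A$ vanishes radially, we get at a point $rz$ of the graph
\[
P_A(\nabla^2\tilde u,\beta')=\tilde u_{rr}\,r^{-d}\,P_A(H(h^\tau),\beta')\qquad\hbox{for all }\beta',
\]
where the last polynomial is the one on $X$. So $h^\tau$ is admissible, and $V(h^\tau)\leq C\tau$ by (\ref{stokes}) and (\ref{mass}). Finally, convexity along the ray gives
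\[
h^\tau(p)\leq2\tilde u(p/2)\leq u(p)-u_0+\tfrac34\tau+C\rho\leq h(p)-u_0+\tau.
\]
\qed

\pf{Proof of Proposition \ref{lower}.} Fix $\tau\in(0,1)$ with $C\tau<\delta$, and take $\rho$ small enough for Lemma \ref{slice} to apply to both $\tau$ and $\tau/16$. If $u_0\leq\tau/8$, then Lemma \ref{fill} gives $\tilde u\geq h$ on $\{\rho\leq t\leq\frac12\}$. Then $h^\tau\geq h$, so $V(h)\leq V(h^\tau)<\delta$, a contradiction. Hence $u_0>\tau/8$, and $h'=h^{\tau/16}$ satisfies $h'\leq h-\tau/16$ on $\{t=1\}$. By homogeneity, $h'\leq h-(\tau/16)\min h_0$ on $X$. \qed

\section{Proof of Theorem \ref{sphere}}

Fix $\delta>0$, and let
\[
E=\{p\in S^d;\ p\cdot p_i<t_i-2\delta\ \hbox{for all }i\}.
\]
If $E$ is empty for every $\delta$ there is nothing to prove, so we assume that it is not. Fix a smooth function $w\geq1$ on $S^d$ such that $w-1$ has compact support in $E$. Fix also a large $D$, and let $B_D$ be the ball of radius $D$ about $o_0$ in $\Hy$. Two more parameters, $L$ large and $\eta$ small, will be sent to their limits first. We write $\ell=\cosh L$. Constants $C$ may depend on $\delta$, $w$, $D$ and the configurations, while constants $C_L$ may also depend on $L$.

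Let $\zeta\geq0$ be smooth and convex on $\R$, with $\zeta=0$ on $(-\infty,-\delta]$ and $\zeta(0)=1$. We apply the preceding sections to
\[
K=\Big\{v\in\R^n;\ |v|^2+\sum_i\zeta(v\cdot p_i-t_i)\leq\tanh^2L\Big\}.
\]
For large $L$, this is a smooth body of positive curvature. Its support function satisfies $t(p_i)\leq t_i$, and $t=\tanh L$ on $E$. Therefore
\begin{equation}\label{round}
g=\ell^2g_{S^d},\qquad A=(\tanh L)\,g,\qquad h_0=\sinh L\qquad\hbox{on }E.
\end{equation}

By Lemma \ref{ext} of the Appendix, there is a smooth $(1+\eta)$-Lipschitz map $T:S^d\to S^d$ with $|T(p_i)-q_i|\leq\delta/2$. Define
\[
Z(p)=\frac{(T(p),t(p))}{\sqrt{1-t(p)^2}}.
\]
The contraction hypothesis enters only through the relations
\begin{equation}\label{short}
\ip ZZ=1,\qquad -\ip Z{o_0}=h_0,\qquad \ip{dZ}{dZ}\leq(1+C_L\eta)\,g.
\end{equation}
The last one holds because $\ip{dZ}{dZ}-g=(|dT|^2-|dp|^2)/(1-t^2)$. For $o\in\Hy$, set
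\[
\psi_o=-\ip Zo,\qquad \Psi_o=w\psi_o,\qquad \VV(o)=\sup\{V(h);\ h\hbox{ admissible},\ h<\Psi_o\}.
\]
The function $\VV$ is defined on the open set $\OO$ of those $o$ for which such an $h$ exists.

\begin{lemma}\label{start}
For large $L$, we have $o_0\in\OO$. Moreover, $\liminf_{L\to\infty}\VV(o_0)\geq\int(1-w^{-d})\,d\sigma$.
\end{lemma}
\pf{Proof.} We have $\Psi_{o_0}=wh_0$. Let $w_s=1+s(w-1)$ for $0\leq s\leq1$. Off the support of $w-1$, the function $w_sh_0$ equals $h_0$. On $E$, it follows from (\ref{round}) that $(H,\beta)/(w_s\ell)\to(g,1)$ uniformly as $L\to\infty$, while $A/g\to1$. By part 2) of Lemma \ref{cone}, $w_sh_0$ is admissible for large $L$, and
\[
M(w_sh_0)=(1+o(1))\,c_dR_d(1)(w_s\ell)^{-n}\qquad\hbox{on }E.
\]
Proposition \ref{V} and (\ref{const}) now give
\[
V(wh_0)=\int_0^1\!\!\int_EM(w_sh_0)(w-1)h_0\,ds\longrightarrow\int(1-w^{-d})\,d\sigma.
\]
Subtracting a small constant from $wh_0$ yields the claim. \qed

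The next lemma is the heart of the proof.

\begin{lemma}\label{sub}
The function $\VV$ is continuous on $\OO$. For large $L$, it satisfies $\Delta\VV\geq-C\ell^{-2}-C_L\eta$ on $\OO\cap B_D$ in the sense of distributions.
\end{lemma}
\pf{Proof.} \emph{Step 1: Penalization.} Let $o$ range over a relatively compact open subset of $\OO$. For small $\eps$, Theorem \ref{pde} gives an admissible $h=h_{\eps,o}<\Psi=\Psi_o$, depending smoothly on $o$, such that $M(h)=\eps(\Psi-h)^{-2}$. Write $M=M(h)$, and set
\[
I=\int_X\frac\eps{\Psi-h}=\int_XM(\Psi-h),\qquad J_\eps(o)=V(h)-I.
\]
By part 4) of Proposition \ref{V}, $\int M$ is bounded, so $I=\sqrt\eps\int\sqrt M\to0$ uniformly. Any admissible function below $\Psi$ is a strict subsolution for small $\eps$, and then lies below $h$. Hence $J_\eps\to\VV$ pointwise. The differential of $J_\eps$ is $\int M\,d\Psi$, which is bounded. The convergence is thus locally uniform, and $\VV$ is continuous. It remains to bound $\Delta J_\eps$ from below for $o\in B_D$.

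\emph{Step 2: The linearized operator.} Let $a=\partial M/\partial H>0$. As a function of $(H,\beta)$, $M$ is homogeneous of degree $-n$. Its linearization at $h$ is therefore
\[
\LL\xi=a\cdot(\nabla^2\xi+\xi g)-\kappa\ip{Y_h}{Y_\xi},\qquad\hbox{where }\ \kappa=\frac{a\cdot H+nM}{\beta^2}>0.
\]
Being the second derivative of $V$, this operator is symmetric. Its quadratic form is thus
\[
Q(\xi)=-\int\xi\LL\xi=\int a(\nabla\xi,\nabla\xi)+b\,\xi^2,\qquad b=-\LL1=\kappa h-a\cdot g.
\]
We have $\LL h=a\cdot H-\kappa(\beta^2-1)=\kappa-nM$, and so
\begin{equation}\label{ident}
n\int Mh-Q(h)=\int\kappa h.
\end{equation}

Since $G=P_A^{1/d}$ is concave and homogeneous, and $(A,1)\in\CC_A$, the derivative of $P_A$ at $(H,\beta)$ in the direction $(A,1)$ is positive. By Euler's relation, this reads $a\cdot A\geq(a\cdot H-dM)/\beta$. Let $\beta_0=\beta(h_0)$. From (\ref{ho}) and $\ip{Y_h}{Y_{h_0}}\leq\beta\beta_0$, we obtain
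\begin{equation}\label{super}
\LL h_0\geq\beta_0(a\cdot A-\kappa\beta)\geq-(2d+1)\frac{\beta_0}\beta M\geq-C_LM.
\end{equation}
Finally, let $F=2\eps(\Psi-h)^{-3}$. By Theorem \ref{pde}, $\LL-F$ maps a positive function to a negative one. Consequently,
\begin{equation}\label{stable}
Q(\xi)+\int F\xi^2>0\qquad\hbox{for all Lipschitz }\xi\neq0.
\end{equation}

\emph{Step 3: The Laplacian of $J_\eps$.} Let $e_1,\dots,e_n$ be an orthonormal basis of $o^\perp$. Along the geodesic through $o$ in the direction $e_k$, we have $\Psi'=-\ip{wZ}{e_k}$ and $\Psi''=\Psi$. The derivative $h'$ solves $\LL h'=F(h'-\Psi')$. By (\ref{stable}), it minimizes $Q(\xi)+\int F(\xi-\Psi')^2$, and the minimum equals $\int F(\Psi'-h')\Psi'$. Differentiating $J_\eps'=\int M\Psi'$ therefore gives
\begin{equation}\label{second}
J_\eps''=\int M\Psi-\min_\xi\Big\{Q(\xi)+\int F(\xi-\Psi')^2\Big\}.
\end{equation}

We now choose the test functions. Write $\psi=\psi_o$. For large $L$, we have $\ell/C\leq\psi\leq C\ell$ and $|\nabla\psi|\leq C$ on $E$. Define
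\[
\mu=\begin{cases}\max(1,h/\psi)&\hbox{on }E,\\ 1&\hbox{elsewhere,}\end{cases}\qquad f=\frac{(\psi-h)_+}{-\ip o{o_0}},\qquad \tilde Z=\mu Z-fo_0.
\]
These are Lipschitz, since $h<w\psi$. Moreover,
\[
1\leq\mu\leq w,\qquad 0\leq f\leq\Psi-h,\qquad f(\mu-1)=0,\qquad -\ip{\tilde Z}o=h,\qquad |\tilde Z-wZ|\leq C_L(\Psi-h),
\]
where the last norm is Euclidean. For a vector-valued $W$, set $\EE(W)=\int a\cdot\ip{dW}{dW}+b\ip WW$. Take $\xi_k=-\ip{\tilde Z}{e_k}$ in (\ref{second}). Then $\sum_kQ(\xi_k)=\EE(\tilde Z)+Q(h)$. Summing over $k$ and using (\ref{ident}), we get
\begin{equation}\label{lap}
\Delta J_\eps\geq\int\kappa h-\EE(\tilde Z)-C_LI.
\end{equation}

Since $-\ip Z{o_0}=h_0$ and $f(\mu-1)=0$, we have $\EE(\tilde Z)=\EE(\mu Z)+2Q(h_0,f)-Q(f)$. By (\ref{super}),
\[
Q(h_0,f)=-\int f\,\LL h_0\leq C_LI,
\]
and by (\ref{stable}), $-Q(f)\leq\int Ff^2\leq2I$. Next, $a\cdot g+b=\kappa h$, and $\int a\cdot g\leq C_L$ by part 4) of Proposition \ref{V}. So (\ref{short}) gives
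\[
\EE(\mu Z)=\int\mu^2\big(a\cdot\ip{dZ}{dZ}+b\big)+a(\nabla\mu,\nabla\mu)\leq\int\mu^2\kappa h+a(\nabla\mu,\nabla\mu)+C_L\eta.
\]
Inserting these estimates in (\ref{lap}), we conclude that
\begin{equation}\label{error}
\Delta J_\eps\geq-\int_{\{\mu>1\}}\big[(\mu^2-1)\kappa h+a(\nabla\mu,\nabla\mu)\big]-C_L(\eta+I).
\end{equation}

\emph{Step 4: The error term.} The set $\{\mu>1\}$ lies in the support of $w-1$. By (\ref{round}), it is covered by at most $C\ell^d$ balls of $g$-radius $1$ centered at its points, and for large $L$ the doubled balls lie in $E$. On a doubled ball, we have $h\leq C\ell$ and $\nabla^2h\geq-C\ell g$, while $h>0$ at the center. The convexity argument in part 4) of Proposition \ref{V}, applied to $h/\ell$, shows that on the unit ball
\[
|\nabla h|\leq C\ell\qquad\hbox{and}\qquad\int\det(H+\ell g)\leq C\ell^d.
\]
On $\{\mu>1\}$ we have $h>\psi\geq\ell/C$. Thus $\ell/C\leq\beta\leq C\ell$ and $|\nabla\mu|\leq C$ there. Since $0<A\leq g$ on $E$, monotonicity of mixed discriminants gives
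\[
\kappa h+a\cdot g\leq C\ell^{-2d-2}\det(H+\ell g)\qquad\hbox{on }\{\mu>1\}.
\]
Each ball contributes at most $C\ell^{-d-2}$ to the integral in (\ref{error}), for a total of at most $C\ell^{-2}$. Letting $\eps\to0$ proves the lemma. \qed

\pf{End of the proof of Theorem \ref{sphere}.} We first check that
\begin{equation}\label{bdry}
\limsup_{\OO\ni o\to o_*}\VV(o)\leq0\qquad\hbox{for every }o_*\in\partial\OO.
\end{equation}
Otherwise there are points $o_k\to o_*$ and admissible functions $h_k<\Psi_{o_k}$ with $V(h_k)$ bounded below by a positive constant. Proposition \ref{lower} lowers all the $h_k$ by a fixed amount. For large $k$, this gives an admissible function below $\Psi_{o_*}$, which contradicts $o_*\notin\OO$.

Next, let $o=(\theta\sinh D,\cosh D)\in\OO\cap\partial B_D$. By Proposition \ref{V}, $\VV(o)\leq\Phi(\min\Psi_o)\leq1$. Suppose that $\theta\cdot q_i\geq t_i+\delta$ for some $i$. Since $p_i\notin E$ and $D$ is large,
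\[
\Psi_o(p_i)=\frac{t(p_i)\cosh D-\theta\cdot T(p_i)\sinh D}{\sqrt{1-t(p_i)^2}}\leq1-\frac\delta2\sinh D.
\]
In that case $\VV(o)\leq\Phi_D:=\Phi(1-\frac\delta2\sinh D)$. So on $\OO\cap\partial B_D$, the function $\VV$ is dominated by a nonnegative continuous function of $\theta$ whose mean is at most
\[
m_D=\sigma\{\theta;\ \theta\cdot q_i<t_i+2\delta\ \hbox{for all }i\}+\Phi_D.
\]
Let $U$ be the harmonic extension of that function to $B_D$. Let $U_1\leq0$ solve $\Delta U_1=1$ in $B_D$ with zero boundary values. By Lemma \ref{sub}, the function $\VV-U+(C\ell^{-2}+C_L\eta)U_1$ is subharmonic on $\OO\cap B_D$. By (\ref{bdry}) and the choice of $U$, its upper limit at the boundary is nonpositive. The maximum principle yields
\[
\VV(o_0)\leq m_D+(C\ell^{-2}+C_L\eta)|U_1(o_0)|.
\]
Choose $\eta=\eta(L)$ with $C_L\eta\to0$, and let $L\to\infty$ and then $D\to\infty$. By Lemma \ref{start},
\[
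\int(1-w^{-d})\,d\sigma\leq\sigma\{\theta;\ \theta\cdot q_i<t_i+2\delta\ \hbox{for all }i\}.
\]
As $w$ increases to $+\infty$ on $E$, the left-hand side tends to $\sigma(E)$. Letting $\delta\to0$ gives (\ref{slepian}), because the boundaries of the caps are null sets.

The union inequality in $S^d$ is (\ref{slepian}) with $t_i=\cos r_i$. The intersection inequality is (\ref{slepian}) for the points $-p_i$, $-q_i$, with $t_i=-\cos r_i$. \qed

\section{Proof of Theorem \ref{euclid}}

Both volumes are continuous in the centers. Replacing $p_i$ by $(1+\eps)p_i$, we may assume that $|q_i-q_j|<|p_i-p_j|$ whenever $p_i\neq p_j$. If $p_i=p_j$, then $q_i=q_j$.

Identify $\R^d$ with a tangent space of $S^d$, and let $\exp$ be the exponential map. For small $s>0$, the points $\exp(sq_i)$ form a contraction of the points $\exp(sp_i)$. Apply Theorem \ref{sphere} with the radii $sr_i$. After division by $s^d$, the four spherical volumes converge as $s\to0$ to the four Euclidean volumes in (\ref{KP}). \qed

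\section{Appendix}

Let $(\Sigma,g)$ be a closed Riemannian manifold of dimension $m\in\{d,n\}$. Let $A>0$ and $\chi$ be smooth symmetric $2$-tensors, and let $e\in\{0,1\}$. Set
\[
H=\nabla^2u+e\,u\,g+\chi,\qquad \beta=\sqrt{1+e\,u^2+|\nabla u|^2},\qquad M(u)=c_d\,\beta^{-(2d+1)}P_A(H,\beta),
\]
and call $u$ admissible if $(H,\beta)\in\CC_A$ everywhere. Given a smooth $\Psi$ and $\eps>0$, a \emph{strict subsolution} is a smooth admissible $\uu<\Psi$ such that $M(\uu)>\eps(\Psi-\uu)^{-2}$.

\begin{theorem}\label{pde}
If a strict subsolution exists, then the equation $M(u)=\eps(\Psi-u)^{-2}$ has a unique smooth admissible solution $u<\Psi$ that lies above all strict subsolutions. It depends smoothly on $\Psi$. The linearization of $M(u)-\eps(\Psi-u)^{-2}$ at this solution maps a positive function to a negative one.
\end{theorem}
\pf{Proof.} With $k=(2d+1)/m$, write the equation as
\[
\FF(u):=G(H,\beta)-(\eps/c_d)^{1/m}\beta^k(\Psi-u)^{-2/m}=0.
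\]
The function $(\beta,s)\mapsto\beta^ks^{-2/m}$ is convex, because $k\geq1+2/m$. By Lemma \ref{cone} and the convexity of $\beta$, the operator $\FF$ is elliptic and concave in the $2$-jet of $u$.

Fix a strict subsolution $\uu$. If $u>\uu$ is a solution, concavity gives $\FF'(u)(u-\uu)\leq-\FF(\uu)<0$. So $\FF'(u)$ is invertible and satisfies the maximum principle. If $v<\Psi$ is admissible and $\FF(v)\geq0$, then $\FF'(u)(v-u)\geq0$, whence $v\leq u$. Together with the implicit function theorem, this proves everything except existence.

We use the continuity method among solutions with $\uu<u<\Psi$. For small $s>0$, the function $\uu+s$ is admissible. It solves the equation with data $\eps_0$ and $\Psi_0=\uu+s+\sqrt{\eps_0/M(\uu+s)}$. If $\eps_0$ is small, $\uu$ is a strict subsolution for these data. It remains one when $(\Psi_0,\sqrt{\eps_0})$ is joined linearly to $(\Psi,\sqrt\eps)$. Openness has been shown, and a solution cannot touch $\uu$ from above. It remains to obtain a priori estimates along the path.

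The function $u$ is bounded. Since $H>0$, we have $\nabla^2u\geq-Cg$, so $|\nabla u|\leq C$. At a minimum of $\Psi-u$, we have $0<H\leq Cg$ and hence $M(u)\leq C$. Thus $\Psi-u\geq c>0$.

For the second derivatives, we use frames and covariant derivatives of the metric $A$. Then
\[
H_{ij}=u_{ij}+\Gamma^l_{ij}u_l+e\,u\,g_{ij}+\chi_{ij}
\]
for a smooth tensor $\Gamma$. After a positive factor is absorbed, the equation becomes $G(H,\beta)=f(x,u)\beta^k$, where $G=P_I^{1/m}$ and $\log f$ has bounded derivatives.

Let $\lambda$ be the largest eigenvalue of $H$. Consider a maximum point of $\log\lambda+\Lambda(\uu-u)$, where $\Lambda\geq1$ is to be chosen. We may assume that $\lambda$ is large there, and that $H$ is diagonal with $H_{11}=\lambda$. Below, constants do not depend on $\Lambda$. Put
\[
G_i=\frac{\partial G}{\partial H_{ii}},\qquad S=\sum_iG_iH_{ii},\qquad \TT=\sum_iG_i,\qquad B=kf\beta^{k-1}-\frac{\partial G}{\partial\beta}.
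\]
Euler's relation gives $G\leq S$ and $\beta B=S+(k-1)G$, so $cS\leq B\leq CS$. At the maximum point,
\begin{equation}\label{max}
H_{11,i}=\Lambda\lambda(u-\uu)_i,\qquad 0\geq\sum_iG_i\Big(\frac{H_{11,ii}}\lambda-\frac{H_{11,i}^2}{\lambda^2}+\Lambda(\uu-u)_{ii}\Big).
\end{equation}

Differentiating the equation once gives $\sum_iG_iH_{ii,l}=B\beta_l+O(S)=O(\lambda S)$. Now differentiate it twice. The formula for the second derivative of a symmetric function of the eigenvalues, the concavity of $G$, and the bounds $0<H_{ii}\leq\lambda$ give $G_i\geq G_1$ and
\[
\sum_iG_iH_{ii,11}\geq\frac2\lambda\sum_{i>1}(G_i-G_1)H_{1i,1}^2+B\beta_{11}-C\lambda S.
\]
The function $\beta$ is uniformly convex in the gradient on bounded sets, and $u_{l11}=H_{11,l}+O(\lambda)=O(\Lambda\lambda)$. Hence $\beta_{11}\geq c\lambda^2-C\Lambda\lambda$. Commuting derivatives,
\[
H_{11,ii}-H_{ii,11}=\Gamma^l_{11}H_{ii,l}-\Gamma^l_{ii}H_{11,l}+O(\lambda).
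\]
Combining these relations with the first part of (\ref{max}), we get
\begin{equation}\label{fourth}
\sum_i\frac{G_iH_{11,ii}}\lambda\geq\frac2{\lambda^2}\sum_{i>1}(G_i-G_1)H_{1i,1}^2+(c\lambda-C\Lambda)S-C\TT-\Lambda\sum_iG_i\Gamma^l_{ii}(u-\uu)_l.
\end{equation}
Since $H(\uu)\geq c_0A$ for some $c_0>0$, and $u>\uu$, we also have
\begin{equation}\label{barrier}
\sum_iG_i(\uu-u)_{ii}\geq c_0\TT-S+\sum_iG_i\Gamma^l_{ii}(u-\uu)_l.
\end{equation}

It remains to control the terms $G_iH_{11,i}^2/\lambda^2$. If $G_i\geq4G_1$, we use $H_{11,i}=H_{1i,1}+O(\lambda)$. The term is then at most $2\lambda^{-2}(G_i-G_1)H_{1i,1}^2+CG_i$. If $G_i<4G_1$, it is at most $C\Lambda^2G_1\leq C\Lambda^2S$, by (\ref{max}). When (\ref{fourth}) and (\ref{barrier}) are inserted in (\ref{max}), the terms containing $\Gamma$ cancel, and we find
\[
0\geq(c\lambda-C\Lambda^2)S+(c_0\Lambda-C)\TT.
\]
Choosing $\Lambda$ with $c_0\Lambda\geq C$ bounds $\lambda$.

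Since $G\geq c$, the pair $(H,\beta)$ now stays in a compact subset of $\CC_A$. The equation is thus uniformly elliptic and concave. The Evans--Krylov theorem and the Schauder estimates \cite[Chapters 17 and 6]{GT} bound all derivatives of $u$, which closes the continuity method. \qed

The last lemma is essentially Valentine's spherical version \cite{Va} of Kirszbraun's theorem. We include its short proof.

\begin{lemma}\label{ext}
If $(q_i)$ is a contraction of $(p_i)$ in $S^d$, then $p_i\mapsto q_i$ extends to a $1$-Lipschitz map from $S^d$ to itself. For every $\eta>0$, this map is a uniform limit of smooth $(1+\eta)$-Lipschitz maps from $S^d$ to itself.
\end{lemma}
\pf{Proof.} It suffices to add one point $p$ at a time from a countable dense set. For $s_i\geq0$, we have $|\sum s_iq_i|\geq|\sum s_ip_i|$. By the minimax theorem, the polyhedron $\{y;\ y\cdot q_i\geq p\cdot p_i\hbox{ for all }i\}$ therefore meets the closed unit ball. If it is unbounded, it meets the sphere, and we map $p$ to a common point. If it is bounded, then $\sum s_iq_i=0$ for some $s_i$ that are all positive. This forces $p_i\cdot p_j=q_i\cdot q_j$ for all $i,j$, and an orthogonal map provides the extension.

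For the approximation, average the extension over rotations of the domain against a smooth bump function near the identity, and project radially to the sphere. \qed

\begin{thebibliography}{99}
\small
\bibitem{AL} G. Aishwarya and D. Li, \emph{The Kneser--Poulsen phenomena for entropy}, Int. Math. Res. Not. (2025), rnaf140. See also arXiv:2609.07041.
\bibitem{ABPR} A. Arman, A. Bondarenko, A. Prymak and D. Radchenko, \emph{The Kneser--Poulsen conjecture for $d+5$ balls and uniform contractions}, arXiv:2611.41086.
\bibitem{Be} R. Berman, \emph{From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).
\bibitem{BC} K. Bezdek and R. Connelly, \emph{Pushing disks apart---the Kneser--Poulsen conjecture in the plane}, J. Reine Angew. Math. 553 (2002), 221--236.
\bibitem{BC2} K. Bezdek and R. Connelly, \emph{The Kneser--Poulsen conjecture for spherical polytopes}, Discrete Comput. Geom. 32 (2004).
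\bibitem{BN} K. Bezdek and M. Nasz\'odi, \emph{The Kneser--Poulsen conjecture for special contractions}, Discrete Comput. Geom. 60 (2018).
\bibitem{Ch} S.-S. Chern, \emph{A simple intrinsic proof of the Gauss--Bonnet formula for closed Riemannian manifolds}, Ann. of Math. 45 (1944).
\bibitem{Cs} B. Csik\'os, \emph{On the volume of the union of balls}, Discrete Comput. Geom. 20 (1998), 449--461.
\bibitem{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem{Ga} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959).
\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{Go} I. Gorbovickis, \emph{Kneser--Poulsen conjecture for a small number of intersections}, Contrib. Discrete Math. 9 (2014), 1--10.
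\bibitem{Gr} M. Gromov, \emph{Monotonicity of the volume of intersection of balls}, Lecture Notes in Math. 1267, Springer, 1987, 1--4.
\bibitem{Gu} B. Guan, \emph{Second-order estimates and regularity for fully nonlinear elliptic equations on Riemannian manifolds}, Duke Math. J. 163 (2014).
\bibitem{HR} C. Hodgson and I. Rivin, \emph{A characterization of compact convex polyhedra in hyperbolic 3-space}, Invent. Math. 111 (1993).
\bibitem{K} M. Kneser, \emph{Einige Bemerkungen \"uber das Minkowskische Fl\"achenma\ss}, Arch. Math. 6 (1955), 382--390.
\bibitem{Li} C.-M. Lin, \emph{On the convexity of general inverse $\sigma_k$ equations}, arXiv:2209.11370.
\bibitem{MQ} V. Mathai and D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology 25 (1986).
\bibitem{P} E. T. Poulsen, \emph{Problem 10}, Math. Scand. 2 (1954), 346.
\bibitem{RS} Q. I. Rahman and G. Schmeisser, \emph{Analytic Theory of Polynomials}, Oxford University Press, 2002.
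\bibitem{Sl} D. Slepian, \emph{The one-sided barrier problem for Gaussian noise}, Bell System Tech. J. 41 (1962).
\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018).
\bibitem{Va} F. A. Valentine, \emph{A Lipschitz condition preserving extension for a vector function}, Amer. J. Math. 67 (1945).
\bibitem{W} H. Weyl, \emph{On the volume of tubes}, Amer. J. Math. 61 (1939).
\bibitem{WP} P. Wu and Q. Peng, \emph{The Kneser--Poulsen volume inequalities for $d+4$ balls}, arXiv:2612.00056.
\end{thebibliography}

\end{document}
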